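\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\abr}[1]{\langle #1\rangle}

\begin{document}

\title[Distinct distances on complex curves]
{Distinct distances on complex curves via heights}
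\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $N$ points on a complex algebraic curve of degree $m$ in $\C^d$ determine at least $N\exp(-C_m(\log N)^{2/3})$ distinct Euclidean distances, and that on average this many are already seen from a single one of the points. The exponent $1$ is optimal in every degree. A complex curve is a real surface, so this carries the exponent of Guth and Katz from the plane to surfaces of arbitrary genus which need not have any symmetry. The proof is arithmetic. Its central step is a height inequality for Cauchy determinants on the level curves of the distance function.
\end{abstract}

\maketitle

\section{Introduction}

For a finite subset $P$ of a Euclidean space and a point $p\in P$, write
\[
\Delta_p(P):=\{\norm{p-q}\,\,|\,\,q\in P\},\qquad \Delta(P):=\bigcup_{p\in P}\Delta_p(P).
\]
Erd\H{o}s \cite{erdos} asked how small $|\Delta(P)|$ can be when $|P|=N$. In the plane, the square grid gives $|\Delta(P)|\lesssim N/\sqrt{\log N}$. The correct power of $N$ is now known both for $\Delta(P)$ and for the \emph{pinned} sets $\Delta_p(P)$.

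\begin{theorem}[Guth-Katz \cite{guthkatz}]\label{thm:gk}
Every set $P$ of $N\ge2$ points in $\R^2$ satisfies $|\Delta(P)|\gtrsim N/\log N$.
\end{theorem}

\begin{theorem}[OpenAI \cite{pinned}]\label{thm:oa}
Fix $\eps>0$. In every set $P$ of $N$ points in $\R^2$, all but $o(N)$ of the points $p$ satisfy $|\Delta_p(P)|\ge N^{1-\eps}$.
\end{theorem}

It is natural to ask what happens when the plane is replaced by another algebraic variety. For real curves in $\R^d$, Charalambides \cite{char} proved that $|\Delta(P)|\gtrsim N^{5/4}$ unless the curve contains an algebraic helix, that is, a line or a closed geodesic of a flat torus. The exponent was raised to $4/3$ by Pach and de Zeeuw \cite{pachdezeeuw} in the plane and by Raz \cite{raz} in general, and then to $3/2$ in the plane by Solymosi and Zahl \cite{solymosizahl}.

For surfaces, much less is understood. One expects that bending a plane should not make it easier to repeat distances, but even this is not known.

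\begin{question}\label{q:surfaces}
Do $N$ points on a real algebraic surface of bounded degree always determine $N^{1-o(1)}$ distinct distances?
\end{question}

For surfaces in $\R^3$, Sharir and Solomon \cite{sharirsolomon} obtained $N^{7/9-o(1)}$, and Mathialagan and Sheffer \cite{mathsheffer} obtained $N^{32/39-o(1)}$ in the non-ruled case. The sharp bound $N^{2/d}$ for arbitrary subsets of $\R^d$, $d\ge3$, does not see the surface at all; see \cite{highdim} and \cite{tyz}. To our knowledge, the answer to Question~\ref{q:surfaces} was previously available only for planes and spheres (for the latter, see \cite{rudnevselig}). The proof of Theorem~\ref{thm:gk} needs a three-dimensional group of motions, while that of Theorem~\ref{thm:oa} needs the squared distance to be a product of two linear forms.

\subsection{Complex curves}

We answer Question~\ref{q:surfaces} for all surfaces which are complex algebraic curves. Throughout, $\C^d=\R^{2d}$ carries the ordinary Euclidean distance,
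\[
\norm{p-q}^2=\sum_{i=1}^d|p_i-q_i|^2.
\]
A complex line is a Euclidean plane. A complex curve of higher degree typically admits no rigid motions, and its intersections with spheres are real algebraic curves of high genus. Linear examples nevertheless exist in every degree.

\begin{example}\label{ex:sharp}
The curve $\{(t,t^m)\,\,|\,\,t\in\C\}$ has degree $m$, and its subset $|t|=1$ is an algebraic helix. The distance between two points of this subset depends only on the ratio of their parameters. Letting $t$ run over the $N$-th roots of unity therefore gives $N$ points with at most $N$ distinct distances.
\end{example}

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $\Gamma\subset\C^d$ be a complex algebraic curve of degree at most $m$ and let $P\subset\Gamma$ consist of $N\ge2$ points. Then
\[
|\Delta(P)|\ \ge\ \frac1N\sum_{p\in P}|\Delta_p(P)|\ \ge\ N\exp\big(-C_m(\log N)^{2/3}\big),
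\]
where $C_m$ depends only on $m$.
\end{theorem}

The curve may be singular or reducible, and nothing is assumed about its coefficients or about the spacing of the points. By Example~\ref{ex:sharp}, the exponent $1$ of $N$ cannot be improved for any $m$. Applying the theorem to the set of exceptional pins gives the following.

\begin{corollary}\label{cor:pins}
In the setting of Theorem~\ref{thm:main}, for each $t\ge2$ at most $t\exp(C_m'(\log t)^{2/3})$ points $p\in P$ satisfy $|\Delta_p(P)|\le t$.
\end{corollary}

\begin{remark}
The case $m=1$ of Corollary~\ref{cor:pins} contains Theorem~\ref{thm:oa}. Our problem is different from that of Sheffer and Zahl \cite{shefferzahl}, who count values of the complex quadratic form $(p_1-q_1)^2+(p_2-q_2)^2$.
\end{remark}

Section~\ref{sect:prereq} gathers the tools that we need. In Section~\ref{sect:further} we say which questions remain open.

\subsection{Outline of proof}

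Write $z=p$ and $w=\bar p$, and treat these as independent variables on two curves $\Gamma$ and $\Gamma'$. The squared distance becomes the bilinear expression $\abr{z-z',w-w'}$. In Step~1 we move a minimal counterexample into a number field and choose coordinates in which the height $h$ of its points is as small as possible. We have no control over $h$ or over the degree of the field, so every later estimate is measured against $h$.

In Step~2 we use minimality. A class of points whose $z$-coordinates are congruent modulo a prime determines only distances divisible by that prime. It follows that small congruence classes carry little of the height.

The main step is Step~3, where this information is passed from the coordinates to the distances. We show that small classes also contribute little to the congruences $\abr{z-z_0,w-w_0}\equiv c$, where $(z_0,w_0)$ is a pin, $c$ is a squared distance from it, and $z$ and $w$ come from \emph{different} points. Such a congruence makes two auxiliary points collide on the circle of squared radius $c$. We bound the collisions by applying the product formula to a Cauchy determinant on that circle.

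In Step~4 we deduce that, at a typical place of the field, the distribution of $\abr{z-z_0,w-w_0}$ for random $w$ hardly depends on $z$. Step~5 shows that this is absurd, roughly because the distribution must contract when $z$ is close to $z_0$.

The general framework is due to \cite{pinned}. From there we take the passage to a number field, the use of extremality against small classes, the random grids at archimedean places and the variance identity of Step~4. In \cite{pinned}, however, a circle is the graph of a M\"obius map from $z$ to $w$, and this is used both to control small classes and to reach the contradiction. Steps~2, 3 and 5 replace those arguments. Step~3 is in the spirit of the determinant method \cite{bombieripila, ellenbergvenkatesh}, and serves as an elementary and uniform substitute for the arithmetic Hodge index theorem \cite{faltings}.

\section{Technical prerequisites}\label{sect:prereq}

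\subsection{Preliminaries}

Constants implied by $\lesssim$ and $O(\cdot)$ depend only on $m$, and a quantity is \emph{bounded} if it is $O(1)$. All ambient dimensions below will be bounded. We write $\abr{z,w}=\sum_iz_iw_i$, without conjugation. We use freely that curves of bounded degree form constructible families, that irreducibility is a constructible condition, and that the finite members of a constructible family have bounded cardinality.

\subsection{Heights}

See \cite{bombierigubler} for background. Let $\K$ be a number field containing the finitely many algebraic numbers under discussion. Normalize the absolute value at each place $v$ so that it extends a standard one on $\Q$, and write $\int\cdots dv$ for the sum over places with weights $[\K_v:\Q_v]/[\K:\Q]$. None of our integrals changes when $\K$ is enlarged. Put $\chi_v=1$ if $v$ is archimedean and $\chi_v=0$ otherwise. Then $\int\chi_v\,dv=1$, and the product formula reads
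\[
\int\log|t|_v\,dv=0\qquad(t\ne0).
\]
For vectors $u\ne u'$, let $\norm{u}_v=\max_i|u_i|_v$ and define
\[
\hgt(u)=\int\log^+\norm{u}_v\,dv,\qquad \lambda_v(u)=\log^+\norm{u}_v+\chi_v,
\]
\[
\delta_v(u,u')=\log^+\frac1{\norm{u-u'}_v}.
\]
A polynomial is identified with its vector of coefficients, and $\lambda_v(u,u',\ldots)$ means $\lambda_v(u)+\lambda_v(u')+\cdots$. For $t\neq0$ we have $\hgt(1/t)=\hgt(t)=\frac12\int\big|\log|t|_v\big|\,dv$. Consequently,
\begin{equation}\label{eq:liouville}
\int\delta_v(u,u')\,dv\lesssim1+\hgt(u)+\hgt(u').
\end{equation}

\begin{lemma}\label{lemma:choice}
Let $W\subset\Qb^a\times\Qb^b$ be constructible. There is a constant $C_W$ such that every non-empty fiber $W_u$ has a point of height at most $C_W(1+\hgt(u))$. If $W_u$ is finite, all of its points obey this bound.
\end{lemma}

\begin{proof}
By Noetherian induction, the projection of $W$ is a finite union of affine locally closed sets over each of which $W$ contains a finite surjective cover. The coordinates on such a cover satisfy monic equations whose coefficients are regular functions of $u$, and this bounds their heights. For the last assertion, apply the first to tuples of distinct points of $W_u$.
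\end{proof}

\subsection{Curves}

Let $Y\subset\Qb^e$ be an irreducible curve. Its \emph{Chow form} $\Psi(H,U)$ is a polynomial in the coefficients of two affine functions $H$ and $U$. It has degree $\deg Y$ in each, depends only on $H\wedge U$, and vanishes exactly when their homogenizations have a common zero on the projective closure of $Y$; see \cite[Chapter 3]{gkz}. Thus $\Psi(H,1)$ does not depend on the constant term of $H$, and it vanishes exactly when the linear part of $H$ vanishes at a point at infinity of $Y$. When $\Psi(H,1)\ne0$,
\begin{equation}\label{eq:chow}
\Psi(H,U)=\Psi(H,1)\prod_aU(a),
\end{equation}
where $a$ runs over the $\deg Y$ zeros of $H$ on $Y$, with multiplicity.

\begin{lemma}\label{lemma:model}
Let $h\ge1$. Suppose that $Y$ has bounded degree and contains more than $(\deg Y)^2$ points of height at most $h$. Then $Y$ has a Chow form of height $O(h)$. If $e\ge2$, there are also a linear map $\pi:\Qb^e\to\Qb^2$, an irreducible polynomial $f(\xi_1,\xi_2)$ and a polynomial map $R$, all of bounded degree and height $O(h)$, such that $\pi(Y)$ is dense in $\{f=0\}$, the derivative $f_1=\partial f/\partial\xi_1$ is non-zero, and
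\begin{equation}\label{eq:inverse}
f_1(\pi a)\,a=R(\pi a)\qquad(a\in Y).
\end{equation}
\end{lemma}

\begin{proof}
By B\'ezout's theorem, $(\deg Y)^2+1$ of the given points determine $Y$ among the irreducible curves of its degree. Lemma~\ref{lemma:choice} therefore supplies $\Psi$. Take $\pi a=(\abr{u,a},\abr{u',a})$ and $f(\xi)=\Psi(\abr{u,\cdot}-\xi_1,\abr{u',\cdot}-\xi_2)$. For generic $u,u'$ the map $\pi$ is birational on $Y$, the polynomial $f$ is the irreducible equation of the image, and $f_1\neq0$. Lemma~\ref{lemma:choice} gives such $u,u'$ of height $O(h)$. The identity $f(\pi a)=0$ holds for all $u$, and differentiating it in $u$ gives \eqref{eq:inverse}.
\end{proof}

The next lemma says that a point at which $H$ is small lies near a zero of $H$. It will matter that the last argument of the error term does not depend on the constant term of $H$.

\begin{lemma}\label{lemma:nearzero}
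If $\Psi(H,1)\ne0$, $z\in Y$ and $H(z)\ne0$, then
\[
\log\frac1{|H(z)|_v}\le(\deg Y)\max_{a\in Y,\,H(a)=0}\delta_v(a,z)+O\big(\lambda_v(\Psi,H,z,\Psi(H,1)^{-1})\big).
\]
\end{lemma}

\begin{proof}
Over the algebraic closure of $\K_v$, choose $u$ with $\norm{u}_v=1$ such that $|\abr{u,a-z}|_v\ge e^{-O(\chi_v)}\norm{a-z}_v$ for each of the boundedly many zeros $a$. Let $U=\abr{u,\cdot-z}$. Both $H-H(z)$ and $U$ vanish at $z$, so $\Psi(H-H(z),U)=0$. Hence
\[
|\Psi(H,U)|_v\le|H(z)|_v\exp O(\lambda_v(\Psi,H,z)).
\]
Compare this with \eqref{eq:chow}.
\end{proof}

\subsection{Levels and cells}

The following is a version of the construction in \cite{pinned}.

\begin{definition}[Level]
A \emph{level} is a pair $\ell=(v,r)$, where $v$ is a place and $r\in\R$. Levels carry the measure $d\ell=dv\,dr$. If $v$ is finite, the \emph{cells} at level $\ell$ are the closed balls of radius $e^{-r}$ in $\K$. If $v$ is archimedean, we embed $\K$ in $\C$ by $v$ and take the cells of a square grid of side $e^{-r}$, rotated and translated uniformly at random. Every expression involving cells is averaged over this grid.
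\end{definition}

Let $k_\ell(t-t')$ be the probability that $t$ and $t'$ lie in the same cell. Then $k_\ell(t)=\phi_v(e^r|t|_v)$. At finite places $\phi_v=\one_{[0,1]}$. At archimedean places $\phi_v$ is a fixed non-increasing function which vanishes on $[\sqrt2,\infty)$ and satisfies $1-\phi_v(x)\le2x$. In both cases
\[
\int_\R(k_{(v,r)}(t)-\one_{r<0})\,dr=-\log|t|_v+\kappa\chi_v
\]
for an absolute constant $\kappa$. Using the product formula and the monotonicity of $\phi_v$, we obtain for $t,t'\ne0$ that
\begin{align}
\int(k_\ell(t)-\one_{r<0})\,d\ell&=\kappa,\label{eq:k1}\\
\int|k_\ell(t)-k_\ell(t')|\,d\ell&=2\hgt(t/t'),\label{eq:k2}\\
\int|k_\ell(t)-\one_{r<0}|\,d\ell&\lesssim1+\hgt(t).\label{eq:k3}
\end{align}

\subsection{Combinatorial geometry}

We need the packing theorem of \cite{haussler}, applied to the dual of a set system. (Bounded VC-dimension is preserved by duality; see \cite[Section 10.3]{matousek}.)

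\begin{theorem}[Haussler]\label{thm:haussler}
Let $Q$ be a finite set, and let $A$ be a random member, with any distribution, of a family of subsets of $Q$ of bounded VC-dimension. For $0<\beta<1$, there is a partition of $Q$ into $\lesssim\beta^{-O(1)}$ parts such that any two points in the same part are separated by $A$ with probability at most $\beta$.
\end{theorem}

\section{Step 1: Reduction to an arithmetic problem}\label{sect:reduction}

\begin{definition}[Configuration]
Let $1\le d\le m$. Let $\Gamma,\Gamma'\subset\Qb^d$ be irreducible curves of degree at most $m$, neither contained in an affine hyperplane, and put $S=\Gamma\times\Gamma'$. Write points of $S$ as $p=(z_p,w_p)$, and set
\[
D(p,q)=\abr{z_p-z_q,w_p-w_q}.
\]
A \emph{configuration} is a finite set $P\subset S$ such that $D(p,q)\ne0$ for all distinct $p,q\in P$. For $B\subset P$, let $I(B)$ be the number of pairs $(p,c)$ such that $p\in B$ and $c=D(p,q)$ for some $q\in B\setminus\{p\}$.
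\end{definition}

The maps $p\mapsto z_p$ and $p\mapsto w_p$ are injective on a configuration. Hence a hyperplane contains at most $m$ of the $z_p$, and at most $m$ of the $w_p$.

\begin{proposition}\label{prop:main}
Let $0<s\le\frac12$ and let $P$ be a configuration of $N\ge2$ points such that
\begin{equation}\label{eq:minimal}
I(B)\ge(|B|/N)^{2-s}I(P)\qquad\text{for all }B\subset P\text{ with }|B|\ge2.
\end{equation}
Then $I(P)\ge N^2\exp(-C/s^2)$, where $C$ depends only on $m$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Proposition~\ref{prop:main}]
We may suppose that $N$ is large and, keeping at least $N/m$ of the points, that $\Gamma$ is irreducible. Its complex affine span has dimension at most $m$, and we take this span as the ambient space. The map $p\mapsto(p,\bar p)$ sends $P$ into the product of $\Gamma$ with its complex conjugate, and turns the squared distance into $D$.

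The existence of two curves and $N$ points with a prescribed pattern of equalities among the numbers $D(p,q)$ is a first-order statement about algebraically closed fields of characteristic zero. It holds over $\C$, so it holds over $\Qb$. Thus we may assume that $P$ is a configuration, and we must bound $I(P)$ from below.

Choose $B\subset P$ with $|B|\ge2$ to minimize $I(B)/|B|^{2-s}$. Proposition~\ref{prop:main} applies to $B$ and gives
\[
\frac{I(P)}{N^{2-s}}\ge\frac{I(B)}{|B|^{2-s}}\ge\exp(-C/s^2).
\]
Take $s=(\log N)^{-1/3}$.
\end{proof}

The rest of the proof is devoted to Proposition~\ref{prop:main}. Fix $P$ satisfying \eqref{eq:minimal}, put
\[
F=I(P)/N^2\ge1/N,
\]
and assume that $F<\exp(-C/s^2)$ for a large constant $C$. In particular $F$ is small and $N$ is large. We will obtain a contradiction.

\subsection{Circles}

For $p\in P$ and $c\in\Qb$, define the \emph{circle}
\[
Y_{p,c}=\{x\in S\,\,|\,\,D(p,x)=c\}.
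\]
It is a curve of bounded degree.

\begin{lemma}\label{lemma:spread}
A curve of bounded degree in $S$ contains $\lesssim\sqrt FN$ points of $P$.
\end{lemma}

\begin{proof}
We may assume that the curve is irreducible and contains $M\ge2$ points of $P$. For each such point $p$, the polynomial $D(p,\cdot)$ vanishes at $p$ and not at the others. It is therefore non-constant on the curve, and takes each value there a bounded number of times. Hence $FN^2=I(P)\gtrsim M^2$.
\end{proof}

\begin{lemma}\label{lemma:irred}
For all but $O(1)$ points $p\in P$, all but $O(1)$ of the circles $Y_{p,c}$ are irreducible.
\end{lemma}

\begin{proof}
Parametrize a branch of $\Gamma'$ at infinity by Laurent series $w(\tau)=\tau^{-j}(\omega+O(\tau))$, with $j\ge1$ and $\omega\ne0$. The function $\abr{\cdot,\omega}$ is non-constant on $\Gamma$. So for all but $O(1)$ points $p$, the curve $\Gamma$ is smooth at $z_p$ and has the local parameter $u=\abr{z-z_p,\omega}$ there. For such $p$,
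\[
\tau^jD\big(p,(z(u),w(\tau))\big)=u+\tau E(u,\tau)
\]
with $E$ a power series. Let $c$ be an indeterminate. The formal implicit function theorem solves $u+\tau E(u,\tau)=c\tau^j$ with $u\in\tau\Qb[c][[\tau]]$. This produces a point of $S$ over $\Qb(c)((\tau))$ at which $D(p,\cdot)=c$. The field generated by its coordinates contains $c$ and $w(\tau)$, so it has transcendence degree two and is the function field $\Qb(S)$.

Since $\Qb(c)$ is algebraically closed in $\Qb(c)((\tau))$, it is algebraically closed in $\Qb(S)$. The generic fiber of $D(p,\cdot)$ is thus geometrically irreducible, and only finitely many fibers are reducible. Their number is bounded by constructibility.
\end{proof}

\subsection{Choice of coordinates}

By a \emph{change of frame} we mean a pair of invertible affine changes of the variables $z$ and $w$ which multiplies $D$ by a non-zero constant. It preserves all of our hypotheses. Given $Q\subset P$, choose $p,q,y,y'\in Q$ independently and uniformly, and let
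\begin{equation}\label{eq:g}
g=\abr{z_p-z_q,w_y-w_{y'}}.
\end{equation}
Let $g'$ be an independent copy of $g$. Note that $\Pr(g=0)\lesssim1/|Q|$, and that $g/g'$ does not depend on the frame.

\begin{lemma}\label{lemma:frame}
After a change of frame, there are $h\ge1$ and $Q\subset P$ with $|Q|\ge N/2$ such that every point of $Q$ has height at most $h$ and
\[
\E\big[\hgt(g/g')\,\big|\,gg'\ne0\big]\gtrsim h.
\]
\end{lemma}

\begin{proof}
Let $h_0$ be the infimum of those $h\ge1$ for which, in some frame, at least $N/2$ points of $P$ have height at most $h$. Put $h=2h_0$, choose such a frame, and let $Q$ be the set of those points. Write $h_1$ for the conditional expectation in the statement. We must show that $h_0\lesssim h_1$.

If $g_1$ and $g_2$ each have the distribution of $g$, but are not necessarily independent, then comparing both with an independent non-zero copy shows that
\begin{equation}\label{eq:dependent}
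\E\big[\hgt(g_1/g_2)\one_{g_2\ne0}\big]\le2h_1.
\end{equation}
For four random points $p_i\in Q$, the numbers $t_i=\abr{z_{p_i},w_y-w_{y'}}$ are distinct with probability at least $\frac12$. Among four distinct complex numbers, the largest distance is at least $\sqrt2$ times the smallest. Applying this at each archimedean place shows that the heights of the ratios $(t_i-t_j)/(t_{i'}-t_{j'})$ sum to at least $\log\sqrt2$. Thus $h_1\gtrsim1$ by \eqref{eq:dependent}.

Next choose $p_0,\ldots,p_d,q_0,\ldots,q_d\in Q$ at random, and put $\zeta_j=z_{p_j}-z_{p_0}$ and $\omega_i=w_{q_i}-w_{q_0}$ for $1\le i,j\le d$. With probability at least $\frac12$, both families are bases and $g_0=\abr{\zeta_1,\omega_1}\ne0$. In that case define a change of frame by
\[
\tilde z_i=\abr{z-z_{p_0},\omega_i}/g_0,\qquad w-w_{q_0}=\sum_i\tilde w_i\omega_i.
\]
The vector $\tilde w$ solves the invertible linear system with matrix $\abr{\zeta_j,\omega_i}/g_0$ and right-hand side $\abr{\zeta_j,w-w_{q_0}}/g_0$. By \eqref{eq:dependent} and Cramer's rule, the expected height of a random point of $Q$ in this frame is $O(h_1)$. Hence there is a frame in which a set $Q'$ of at least $N/4$ points has heights $O(h_1)$. In this frame, $\Gamma$ and $\Gamma'$ have Chow forms of height $O(h_1)$ by Lemma~\ref{lemma:model}.

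For at least $N/2$ points $p\in P$, the function $D(p,\cdot)$ takes at most $2FN+1$ values on $P$. Fix such a $p$, and consider the equations
\[
D(x,q)=D(x,q')\qquad\text{for all }q,q'\in Q'\text{ with }D(p,q)=D(p,q').
\]
They are affine in $x$, with coefficients of height $O(h_1)$, and at most $2d$ of them imply the rest. We claim that $x=p$ is their only solution in $S$. Lemma~\ref{lemma:choice} then gives $\hgt(p)\lesssim h_1$, so that $h_0\lesssim h_1$.

Suppose that $x\ne p$ is another solution, say with $z_x\ne z_p$. On the curve $\{z_p\}\times\Gamma'$ the function $D(p,\cdot)$ vanishes, while $D(x,\cdot)$ is non-constant. As $D(p,\cdot)$ is not identically zero, the two functions are algebraically independent on $S$. Away from a curve of bounded degree, containing the singular and critical points, they therefore define a map with fibers of bounded size. This map takes at most $2FN+1$ values on $Q'$. Lemma~\ref{lemma:spread} now gives $N/4\lesssim\sqrt FN$, which is false for small $F$.
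\end{proof}

We fix this frame, together with $h$ and $Q$, and Chow forms $\Psi,\Psi'$ of $\Gamma,\Gamma'$ of height $O(h)$. From now on, random points are drawn independently and uniformly from $Q$ unless stated otherwise.

\section{Step 2: Small classes carry little height}\label{sect:classes}

For a level $\ell=(v,r)$ with $r\ge0$ and a point $p\in Q$, let
\[
\mu_\ell(p)=\Pr_q\big(q\ne p,\ \norm{z_p-z_q}_v\le e^{-r}\big).
\]
By \eqref{eq:liouville}, $\int_{r\ge0}\E_p\,\mu_\ell(p)\,d\ell\lesssim h$. The minimality of $P$ allows us to lower the exponent. This is the only place where \eqref{eq:minimal} is used.

\begin{lemma}\label{lemma:classes}
We have
\[
\int_{r\ge0}\E_p\big[\mu_\ell(p)^{1-s}\big]\,d\ell\lesssim h.
\]
The same holds with $w$ in place of $z$.
\end{lemma}

\begin{proof}
At each level we choose $O(1)$ partitions of $Q$ into blocks of $z$-diameter at most $e^{-r+O(\chi_v)}$, in such a way that each set $\{q\,\,|\,\,\norm{z_p-z_q}_v\le e^{-r}\}$ lies in a block of one of them. At a finite place we use balls. At an archimedean place we use $2^{2d}$ translates of a cubical grid of side $4e^{-r}$. It suffices to bound, for each partition, the integral of
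\[
\sum_{B:\,|B|\ge2}(|B|/N)^{2-s}.
\]

Call $p$ \emph{large} at level $\ell$ if $\lambda_v(p)>r/2$. Each point of $Q$ is large on a set of levels with $r\ge0$ of measure $O(h)$. Let $B^\circ$ be the set of points of $B$ which are not large. If $|B^\circ|\le|B|/2$, then $(|B|/N)^{2-s}\le2|B\setminus B^\circ|/N$, so these blocks contribute $O(h)$ in total.

Every other block has $|B^\circ|\ge2$, and \eqref{eq:minimal} gives
\[
(|B|/N)^{2-s}\le4I(B^\circ)/I(P).
\]
A pair $(p,c)$ counted by $I(B^\circ)$ satisfies $|c|_v\le e^{-r/2+O(\chi_v)}$, and is counted by at most one block of the partition. Since $c\ne0$ and $\hgt(c)\lesssim h$, each pair is counted on a set of levels of measure $O(h)$. There are at most $I(P)$ pairs.
\end{proof}

\section{Step 3: From coordinates to distances}\label{sect:cauchy}

\subsection{Cauchy determinants}

The following inequality holds on every curve. It says that if the points of one set are often close to each other, then they are also often close to any second set of sufficient size.

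\begin{proposition}\label{prop:cauchy}
Let $Y$ and $h$ be as in Lemma~\ref{lemma:model}, with $e\ge2$. There are a set $Y_0\subset Y$ of bounded size and a bounded constant $C_0$ with the following property. Let $a_1,\ldots,a_M\in Y\setminus Y_0$ be distinct, and let $T\subset Y$ be a finite set of at least $C_0M$ further points. If all these points have height $O(h)$, then
\[
\sum_{i=2}^M\int\max_{j<i}\delta_v(a_i,a_j)\,dv\lesssim\sum_{i=1}^M\int\max_{b\in T}\delta_v(a_i,b)\,dv+M(h+\log M).
\]
\end{proposition}

\begin{proof}
Take $\pi,f,R$ from Lemma~\ref{lemma:model} and let $Y_0=\{a\in Y\,\,|\,\,f_1(\pi a)=0\}$. Remove $Y_0$ from $T$. By \eqref{eq:inverse}, $\pi$ is injective off $Y_0$. For distinct $a,b\in Y\setminus Y_0$ we have
\[
|\delta_v(\pi a,\pi b)-\delta_v(a,b)|\lesssim\lambda_v\big(\pi,f,R,a,f_1(\pi a)^{-1}\big).
\]
One direction holds because $\pi$ is linear. For the other, if $\delta_v(\pi a,\pi b)$ exceeds a large multiple of the right-hand side, then $|f_1(\pi b)|_v\ge e^{-\chi_v}|f_1(\pi a)|_v$, and \eqref{eq:inverse} bounds $a-b$. The error does not depend on $b$, and for $a=a_i$ its integral is $O(h)$. We may therefore assume that $Y$ is the plane curve $f=0$ and that $f_1(a_i)\ne0$ for all $i$.

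Define polynomials in $\alpha=(\alpha_1,\alpha_2)$ and $\beta=(\beta_1,\beta_2)$ by
\[
A_1=\frac{f(\alpha_1,\beta_2)-f(\alpha)}{\alpha_2-\beta_2},\qquad A_2=\frac{f(\alpha_1,\beta_2)-f(\beta)}{\alpha_1-\beta_1}.
\]
On $Y\times Y$ we have $(\alpha_2-\beta_2)A_1=(\alpha_1-\beta_1)A_2$. So for distinct $\alpha,\beta\in Y$ the classical Cauchy kernel
\[
\mathcal K(\alpha,\beta)=\frac{A_1(\alpha,\beta)}{\alpha_1-\beta_1}=\frac{A_2(\alpha,\beta)}{\alpha_2-\beta_2}
\]
is well defined by whichever expression has a non-zero denominator. Since $A_2(a_i,a_i)=f_1(a_i)\ne0$, the function $\mathcal K(a_i,\cdot)$ has a pole at $a_i$, and it has no other pole on $Y$. These $M$ functions are thus linearly independent. A non-trivial combination of them is a rational function of degree $O(M)$, and has $O(M)$ zeros on $Y$. If $C_0$ is large enough, it follows that there are $b_1,\ldots,b_M\in T$ with
\[
\mathcal D=\det\big(\mathcal K(a_i,b_j)\big)_{i,j=1}^M\ne0.
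\]

Fix a place $v$. Using the expression for $\mathcal K(a,b)$ with the larger denominator gives
\begin{equation}\label{eq:entry}
\log|\mathcal K(a,b)|_v\le\delta_v(a,b)+O(\lambda_v(f,a,b)).
\end{equation}
If $\delta_v(a,a')>\delta_v(a,b)+\chi_v$, then replacing $a$ by $a'$ changes the size of that denominator by a factor of at most $e^{\chi_v}$. In that case,
\begin{equation}\label{eq:difference}
\log|\mathcal K(a,b)-\mathcal K(a',b)|_v\le2\delta_v(a,b)-\delta_v(a,a')+O(\lambda_v(f,a,b)).
\end{equation}

Let $x_i=\max_{j<i}\delta_v(a_i,a_j)$, with $x_1=0$, and let $x_i'=\max_j\delta_v(a_i,b_j)$. Whenever $x_i>x_i'+\chi_v$, subtract from row $i$ the original row $j<i$ at which the first maximum is attained. These operations form a unipotent triangular matrix, so they preserve $\mathcal D$. By \eqref{eq:difference} for the altered rows and \eqref{eq:entry} for the others, the logarithm of the absolute value of the entry $(i,j)$ is now at most $2x_i'-x_i+O(\lambda_v(f,a_i,b_j))$. Each row and each column occurs once in each term of the determinant, so
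\[
\log|\mathcal D|_v\le\sum_i(2x_i'-x_i)+O\Big(\sum_i\lambda_v(f,a_i,b_i)\Big)+\chi_v\log M!.
\]
Integrate in $v$ and apply the product formula.
\end{proof}

\subsection{Light cells}

For distinct $p,q\in Q$ and random $y\in Q$, consider the probability measures
\[
\rho_p=\text{law of }D(p,y),\qquad \sigma_{pq}=\text{law of }t_y:=\abr{z_q-z_p,w_y-w_p}.
\]
We usually drop the subscripts. The atoms of $\rho$ have mass $O(\sqrt F)$ by Lemma~\ref{lemma:spread}, and those of $\sigma$ have mass $O(1/N)$. For finitely supported signed measures $\nu,\nu'$ and a cell $B$, write
\[
[\nu,\nu']_B=\sum_{t,t'\in B,\ t\ne t'}\nu(t)\nu'(t').
\]
Let $n$ be a positive integer with $n^{10}F\le1$. A cell $B$ at level $(v,r)$ is \emph{light} if $r\ge0$ and $(\rho+\sigma)(B)\le1/n$.

\begin{proposition}\label{prop:light}
We have
\[
\E_{p\ne q}\int\sum_{B\text{ light}}[\rho,\sigma]_B\,d\ell\lesssim n^{-s}h.
\]
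\end{proposition}

\begin{proof}
Draw $c$ from $\rho_p$. We must bound the integral over levels of the probability of the event
\begin{equation}\label{eq:event}
t_y\ne c,\quad\text{and $t_y$ and $c$ lie in the same light cell.}
\end{equation}
For fixed $p,q,c,y$, this integral is $O(h)$ by \eqref{eq:k3}. We may therefore assume that $n$ is large, and discard any set of quadruples $(p,q,c,y)$ of probability $O(1/n)$.

Write $Y=Y_{p,c}$. By Lemmas~\ref{lemma:spread} and \ref{lemma:irred}, $Y$ is reducible with probability $O(\sqrt F)$. There are at most $I(P)+N$ possible pairs $(p,c)$, so $|Q\cap Y|<n^4$ with probability $O(n^4F)$. We discard both cases. For $x\in Q$, define the affine functions
\[
H_x(z)=\abr{z-z_p,w_x-w_p}-c,\qquad H'_x(w)=\abr{z_x-z_p,w-w_p}-c.
\]
Call $x$ \emph{regular} if $\Psi(H_x,1)\Psi'(H'_x,1)\ne0$. This product does not depend on $c$, and for each $p$ all but $O(1)$ points are regular. We discard the irregular $q$ and $y$. For regular $x$, the fibers
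\[
A(x)=\{a\in Y\,\,|\,\,z_a=z_x\},\qquad A'(x)=\{a\in Y\,\,|\,\,w_a=w_x\}
\]
each have between $1$ and $m$ points, of height $O(h)$ by Lemma~\ref{lemma:choice}. The sets $A(q)$ and $A'(y)$ are disjoint exactly when $t_y\ne c$. If that holds and $q,y$ are regular, put
\[
\Theta_v(q,y)=\max\{\delta_v(a,a')\,\,|\,\,a\in A(q),\ a'\in A'(y)\}.
\]
Otherwise put $\Theta_v(q,y)=0$.

\smallskip
\emph{Congruences force collisions.} We have $t_y-c=H_y(z_q)=H'_q(w_y)$. Lemma~\ref{lemma:nearzero} on $\Gamma$ provides a point of $A'(y)$ whose $z$-coordinate is near $z_q$, and on $\Gamma'$ it provides a point of $A(q)$ whose $w$-coordinate is near $w_y$. Thus \eqref{eq:event} implies
\[
r\le m\Theta_v(q,y)+e_v(c)+e_v(q)+e_v(y),
\]
where, for a suitable bounded $C_1$,
\[
e_v(c)=C_1\lambda_v(c,p,\Psi,\Psi'),\qquad e_v(x)=C_1\lambda_v\big(x,\Psi(H_x,1)^{-1},\Psi'(H'_x,1)^{-1}\big).
\]
Each error has integral $O(h)$, and $e_v(y)$ does not depend on $c$.

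Given $p,q,c$, the event \eqref{eq:event} has probability at most $1/n$ over $y$. Given $p,q,y$, it has probability at most $1/n$ over $c$. It follows that the cases $r\le6e_v(c)$, $r\le6e_v(q)$ and $r\le6e_v(y)$ contribute $O(h/n)$. In the remaining case $r\le2m\Theta_v(q,y)$. For fixed $p,q,c$, its contribution is at most
\[
\int_{r>0}\min\Big(\frac1n,\ \Pr_y\big(2m\Theta_v(q,y)\ge r\big)\Big)d\ell\lesssim\frac1n\,\E_{y_1,\ldots,y_n}\int\max_{j\le n}\Theta_v(q,y_j)\,dv,
\]
because $\min(1,nx)\le2(1-(1-x)^n)$ for $0\le x\le1$. Let $J(p,c)$ be the last expectation, averaged also over $q$, and set $J(p,c)=0$ for discarded pairs $(p,c)$. It remains to show that $\E_cJ(p,c)\lesssim n^{1-s}h$.

\smallskip
\emph{Collisions are rare.} Draw $q_1,\ldots,q_n,y_1,\ldots,y_n$ from $Q$. Draw $b_1,\ldots,b_{n'}$ independently and uniformly from $Q\cap Y$, where $n'=\lceil2C_0mn\rceil$. Since $|Q\cap Y|\ge n^4$, the following all hold with probability $1-O(n^{-2})$: the sampled points are distinct and regular, and the $2n$ sets $A(q_i),A'(y_j)$ are pairwise disjoint and avoid $Y_0$. These sets then contain none of the $b_j$, because $z$ and $w$ are injective on $Q$.

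In this event, apply Proposition~\ref{prop:cauchy} with $T=\{b_1,\ldots,b_{n'}\}$, listing first the points of the $A'(y_j)$ and then those of the $A(q_i)$. Its left-hand side is at least
\[
\sum_{i\le n}\int\max_{j\le n}\Theta_v(q_i,y_j)\,dv.
\]
This sum has expectation $nJ(p,c)$. It is always $O(n^2h)$ by \eqref{eq:liouville}, so the complementary event contributes $O(h)$. On the right-hand side, use $\delta_v(a,b)\le\delta_v(z_{q_i},z_b)$ for $a\in A(q_i)$ and $\delta_v(a,b)\le\delta_v(w_{y_j},w_b)$ for $a\in A'(y_j)$. We obtain
\[
J(p,c)\lesssim\E\int\Big(\max_{b_j\ne q}\delta_v(z_q,z_{b_j})+\max_{b_j\ne q}\delta_v(w_q,w_{b_j})\Big)dv+h+\log n,
\]
with empty maxima equal to zero.

If $c$ is drawn from $\rho_p$, then each $b_j$ is uniform in $Q$. By the union bound, for fixed $q$ the first maximum exceeds $r\geq0$ with probability at most
\[
\min(1,n'\mu_\ell(q))\lesssim n^{1-s}\mu_\ell(q)^{1-s}.
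\]
The second maximum is treated in the same way. Lemma~\ref{lemma:classes} now gives $\E_cJ(p,c)\lesssim n^{1-s}h+\log n\lesssim n^{1-s}h$.
\end{proof}

\section{Step 4: Equidistribution}\label{sect:equi}

We can now show that $\sigma_{pq}$ is close to $\rho_p$, and therefore nearly independent of $q$.

\begin{proposition}\label{prop:variance}
If $n^{10}F\le1$, then
\[
\E_{p\ne q}\int\Big(\sum_{B\text{ not light}}\big(\rho(B)-\sigma(B)\big)^2+\sum_{B\text{ light}}[\sigma,\sigma]_B\Big)d\ell\lesssim n^{-s}h.
\]
\end{proposition}

\begin{proof}
Let $\nu=\rho-\sigma$ and $\tau=\rho+\sigma$, and let $\alpha\lesssim\sqrt F$ be the largest atom of $\tau$. Apply \eqref{eq:k1} to $t-t'$, multiply by $\nu(t)\nu(t')$ and sum over $t\ne t'$. Since $\nu$ has total mass zero, the result is
\[
\int_{r<0}\sum_B\nu(B)^2\,d\ell+\int_{r\ge0}\sum_B[\nu,\nu]_B\,d\ell=-\kappa\sum_t\nu(t)^2=O(\alpha).
\]
Both integrals converge absolutely by \eqref{eq:k3}. For a light cell,
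\[
[\nu,\nu]_B\ge[\sigma,\sigma]_B-2[\rho,\sigma]_B.
\]
As $F$ is small, $\alpha\le1/(2n)$. Hence any other cell with $r\ge0$ satisfies $[\tau,\tau]_B\ge\tau(B)(\tau(B)-\alpha)\ge\tau(B)/(2n)$, and so
\[
[\nu,\nu]_B\ge\nu(B)^2-\alpha\tau(B)\ge\nu(B)^2-2n\alpha[\tau,\tau]_B.
\]
By \eqref{eq:k3}, $\int_{r\ge0}\sum_B[\tau,\tau]_B\,d\ell\lesssim h$. Since $n\alpha\lesssim1/n$, the claim follows from Proposition~\ref{prop:light}.
\end{proof}

For $p,q\in Q$, define
\[
G_\ell(p,q)=\E_{y,y'}\,k_\ell\big(\abr{z_p-z_q,w_y-w_{y'}}\big),\qquad G_\ell(p)=\sum_B\rho_p(B)^2.
\]
The function $G_\ell(p,q)$ is symmetric, and equals $\sum_B\sigma_{pq}(B)^2$ for $p\neq q$. Let $G^*_\ell(p,q)$ be the same expectation with the terms $k_\ell(0)$ replaced by zero. It equals $\sum_B[\sigma,\sigma]_B$ for $p\ne q$, and vanishes for $p=q$. Define $G'_\ell(p,q)$ like $G_\ell(p,q)$, with the roles of $z$ and $w$ exchanged. For $0<\eta<1$, call an ordered pair of distinct points $(p,q)$ \emph{deviant} at level $\ell$ if
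\[
|G_\ell(p,q)-G_\ell(p)|>\eta\quad\text{or}\quad|G'_\ell(p,q)-G_\ell(p)|>\eta,
\]
and let $X_\ell$ be the probability that a random pair is deviant.

\begin{corollary}\label{cor:equi}
If $n\ge4/\eta$ and $n^{10}F\le1$, then
\begin{equation}\label{eq:deviant}
\int X_\ell\,d\ell\lesssim\eta^{-2}n^{-s}h.
\end{equation}
If $0<\eps<1$ and $F\le\eps^5$, then
\begin{equation}\label{eq:lowtail}
\int_{r\ge0}\E\big[G^*_\ell(p,q)\one_{G_\ell(p,q)\le\eps}\big]\,d\ell\lesssim\eps^{s/2}h.
\end{equation}
\end{corollary}

\begin{proof}
In the notation of the last proof, the Cauchy-Schwarz inequality gives
\[
|G_\ell(p,q)-G_\ell(p)|\le\sum_B|\nu(B)|\tau(B)\le\frac2n+2\Big(\sum_{B\text{ not light}}\nu(B)^2\Big)^{1/2}.
\]
Our setup is symmetric in $z$ and $w$, so Proposition~\ref{prop:variance} and this inequality have counterparts for $G'_\ell$. Markov's inequality yields \eqref{eq:deviant}.

For \eqref{eq:lowtail}, we may assume by \eqref{eq:k3} that $\eps$ is small. Each cell splits into $O(1)$ pieces on each of which $k_\ell(t-t')\ge\frac12$. Hence $G_\ell(p,q)\le\eps$ implies that $\sigma(B)\lesssim\sqrt\eps$ for every cell. Choose a new integer $n$, with $\eps^{-1/2}\lesssim n\le\eps^{-1/2}$, so that this bound is at most $1/(3n)$. A cell with $r\ge0$ which is not light then has $\rho(B)\ge2\sigma(B)$, and so $[\sigma,\sigma]_B\le\nu(B)^2$. Apply Proposition~\ref{prop:variance}.
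\end{proof}

\section{Step 5: Equidistribution is impossible}\label{sect:end}

Recall the random variables $g,g'$ from \eqref{eq:g}, and put
\[
\Phi_\ell=\E\big[|k_\ell(g)-k_\ell(g')|\one_{gg'\ne0}\big].
\]
By \eqref{eq:k2} and Lemma~\ref{lemma:frame},
\begin{equation}\label{eq:lower}
\int\Phi_\ell\,d\ell\gtrsim h.
\end{equation}
We will contradict this. The first task is to show, at a single level, that if few pairs are deviant then $k_\ell(g)$ is almost constant.

\begin{lemma}\label{lemma:local}
There is $\theta\in(0,1]$, depending only on $m$, such that $\Phi_\ell\lesssim\eta^\theta$ whenever $X_\ell\le\eta$ and $\eta\ge1/N$.
\end{lemma}

\begin{proof}
Fix $\ell$ and drop it from the notation. Choose $y,y'$ and the grid at random, and put $\omega=w_y-w_{y'}$. Declare $p\sim q$ if $\abr{z_p,\omega}$ and $\abr{z_q,\omega}$ lie in the same cell. This is a random equivalence relation on $Q$ with $\Pr(p\sim q)=G(p,q)$. Let the random variable $u_p$ be the proportion of $Q$ in the class of $p$, so that $\E u_p=\E_qG(p,q)$. Since a mean minimizes the mean square deviation,
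\begin{equation}\label{eq:rowvar}
\E_{p,q}\big(G(p,q)-\E u_p\big)^2\le\E_{p,q}\big(G(p,q)-G(p)\big)^2\lesssim\eta.
\end{equation}

The family of all possible classes has bounded VC-dimension. At an archimedean place, a class is cut out by four real half-spaces. At a finite place, take an affine dependence among any $d+2$ vectors $z_p$ and divide by its largest coefficient. This writes one of them as an affine combination of the others with coefficients of absolute value at most one, so every class containing the others contains it too.

Let $0<\beta<1$, and apply Theorem~\ref{thm:haussler} to the class of a random point. For a bounded constant $C_2$, we obtain a partition of $Q$ into $O(\beta^{-C_2})$ parts such that any $p,q$ in the same part satisfy $\E[u_p\one_{p\not\sim q}]\le\beta^2$. For these pairs,
\[
G(p,q)\ge\Pr(u_p\ge\beta)-\beta.
\]
We have $\one_{u\ge\beta}-u\ge u(1-u)-2\beta$ for $0\le u\le1$. Writing $U(p)=\E[u_p(1-u_p)]$, we conclude that
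\[
G(p,q)-\E u_p\ge U(p)-3\beta
\]
whenever $p$ and $q$ are in the same part. Let $\gamma(p)$ be the proportion of $Q$ in the part of $p$. Then $\E_p[1/\gamma(p)]$ is the number of parts, and \eqref{eq:rowvar} gives $\E_p[\gamma(p)(U(p)-3\beta)_+^2]\lesssim\eta$. By the Cauchy-Schwarz inequality,
\[
\E_pU(p)\lesssim\beta+(\eta\beta^{-C_2})^{1/2}\lesssim\eta^\theta
\]
on taking $\beta=\eta^\theta$ with $\theta=1/(C_2+2)$.

Now $2\E_pU(p)$ is the probability that exactly one of two random points $q,q'$ is equivalent to $p$. Averaging over the grid first, we find that
\[
\E\big|k(\abr{z_p-z_q,\omega})-k(\abr{z_p-z_{q'},\omega})\big|\lesssim\eta^\theta.
\]
In other words, resampling $q$ in \eqref{eq:g} changes $k(g)$ by $O(\eta^\theta)$ on average. The same is true of $p$ by symmetry, and of $y$ and $y'$ by the same argument applied to $G'$. Resampling all four in turn transforms $g$ into $g'$.
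\end{proof}

The space of levels has infinite measure, so we must also control the levels at which $k_\ell(g)$ is nearly always $0$ or nearly always $1$.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $C_3$ be a large constant, and set
\[
\eps=\exp(-C_3/s),\qquad\eta=\eps^{3/\theta},\qquad n=\lceil\eta^{-4/s}\rceil.
\]
If $C$ is large in terms of $C_3$, then $n^{10}F\le1$, and hence also $1/N\le F\le\eta^5$. Thus Corollary~\ref{cor:equi} and Lemma~\ref{lemma:local} are available. By \eqref{eq:deviant},
\begin{equation}\label{eq:X}
\int X_\ell\,d\ell\lesssim\eta^2h.
\end{equation}
The levels with $X_\ell>\eta$ have measure $O(\eta h)$, and so contribute $O(\eta h)$ to \eqref{eq:lower}. We sort the other levels by the size of
\[
\bar G_\ell=\E\,k_\ell(g)=\E\,G_\ell(p,q)=\E\,G'_\ell(p,q).
\]
Since $\Pr(g=0)\lesssim1/N$, the estimate \eqref{eq:k3} shows that for $x\ge\eps^2$,
\begin{equation}\label{eq:measure}
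\{r\ge0,\ \bar G_\ell\ge x\}\cup\{r<0,\ 1-\bar G_\ell\ge x\}\quad\text{has measure }O(h/x).
\end{equation}

\smallskip
\emph{Case 1: $\eps^2\le\bar G_\ell\le1-\eps^2$.} By \eqref{eq:measure} and Lemma~\ref{lemma:local}, these levels contribute $O(\eta^\theta\eps^{-2}h)=O(\eps h)$.

\smallskip
\emph{Case 2: $\bar G_\ell<\eps^2$.} We claim that
\begin{equation}\label{eq:rare}
\Pr\big(p\ne q,\ G_\ell(p,q)>\eps\big)\le3X_\ell.
\end{equation}
Let $Q_1=\{p\,\,|\,\,G_\ell(p)>3\eps/4\}$ and $Q_2=\{p\,\,|\,\,G_\ell(p)\le\eps/4\}$. Then
\[
\Pr(p\notin Q_2)\le\Pr\big(G_\ell(p,q)>\eps/8\big)+X_\ell+2/N\le8\eps+\eta+2/N\le\tfrac12.
\]
If $p\in Q_1$ and $q\in Q_2$, the symmetry of $G_\ell(p,q)$ forces one of $(p,q)$ and $(q,p)$ to be deviant. Hence $\Pr(p\in Q_1)\le2X_\ell$. A pair counted in \eqref{eq:rare} either is deviant or has $p\in Q_1$, which proves the claim.

It follows that
\[
\Phi_\ell\le2\,\E\,G^*_\ell(p,q)\le6X_\ell+2\,\E\big[G^*_\ell(p,q)\one_{G_\ell(p,q)\le\eps}\big].
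\]
By \eqref{eq:lowtail} and \eqref{eq:X}, the levels with $r\ge0$ contribute $O(\eps^{s/2}h)$. Those with $r<0$ have measure $O(h)$ by \eqref{eq:measure}, and $\Phi_\ell\le2\eps^2$ on them.

\smallskip
\emph{Case 3: $1-\bar G_\ell<\eps^2$.} Here $\Phi_\ell\le2\E(1-k_\ell(g))\le2\eps^2$. The levels with $r\ge0$ have measure $O(h)$ by \eqref{eq:measure}, so suppose that $r<0$. The proof of \eqref{eq:rare}, applied to $1-G_\ell$, gives $\Pr(1-G_\ell(p,q)>\eps)\le3X_\ell$. The same holds for $G'_\ell$.

Write $g=\abr{\zeta,\omega}$, with $\zeta=z_p-z_q$ and $\omega=w_y-w_{y'}$. Call a vector \emph{long} if its norm at $v$ is at least $e^{|r|/3}$. Then
\[
\E\big[(1-k_\ell(g))\one_{\zeta\text{ long}}\big]=\E\big[(1-G_\ell(p,q))\one_{\zeta\text{ long}}\big]\le3X_\ell+\eps\Pr(\zeta\text{ long}).
\]
Since $\hgt(\zeta)\lesssim h$, we have $\int_{r<0}\Pr(\zeta\text{ long})\,d\ell\lesssim h$. So long vectors $\zeta$ contribute $O(\eps h)$, and likewise long vectors $\omega$. If neither is long, then $1-k_\ell(g)\lesssim\chi_ve^{-|r|/3}$. This last part contributes
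\[
\lesssim\int_{-\infty}^0\min(\eps^2,e^{-|r|/3})\,dr\lesssim\eps.
\]

\smallskip
Altogether,
\[
\int\Phi_\ell\,d\ell\lesssim\eps^{s/2}h=e^{-C_3/2}h,
\]
with an implied constant depending only on $m$. For large $C_3$ this contradicts \eqref{eq:lower}. This proves Proposition~\ref{prop:main}, and with it Theorem~\ref{thm:main}.
\end{proof}

\section{Further remarks}\label{sect:further}

The proof does not use that $\Gamma'$ is the complex conjugate of $\Gamma$. It gives the same bound for the values of $\abr{z_p-z_q,w_p-w_q}$ on any finite subset of a product of two irreducible complex curves of bounded degree, each spanning $\C^d$, provided that these values are non-zero for $p\neq q$.

We have not answered Question~\ref{q:surfaces} for all surfaces. What is special about a complex curve is that the complexified circle of radius zero about $p$ contains the curves $z=z_p$ and $w=w_p$. Each of these belongs to a family which partitions the surface into curves with all mutual distances zero, and the blocks of Step~2 come from these families. For a general surface in $\R^3$ the circle of radius zero is irreducible, and we know of no replacement for the blocks.

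Our argument also does not improve the exponents of \cite{raz, solymosizahl} for real curves, where it remains open whether the bound $N^{2-o(1)}$ holds on every curve with no helical component. The corresponding statement for general polynomials is false, by a construction of Pohoata \cite{pohoata} in number fields of large degree. By analogy with \cite{char}, one may ask whether $|\Delta(P)|\gtrsim N^{1+c}$ on every complex curve which contains no algebraic helix. Pinned distances cannot detect such a gap.

Finally, we have no reason to think that the power $2/3$ of the logarithm in Theorem~\ref{thm:main} is optimal. It arises because Step~2 is used at two scales, $\eps$ and $n$, and each use costs a factor $1/s$ in the exponent.

\end{document}
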